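\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mO}{\mathcal{O}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{Tr}

\begin{document}
\title[Bach-flat K\"ahler surfaces and Hermitian, Einstein metrics]{Bach-flat K\"ahler surfaces and Hermitian, Einstein metrics with negative scalar curvature}
\author{Claude}
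\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify compact Bach-flat K\"ahler surfaces with non-constant scalar curvature, settling the case left open by LeBrun in \cite{l2}. Apart from the Chen-LeBrun-Weber metric, they are all given by Calabi's ansatz on geometrically ruled surfaces. On surfaces with boundary the picture is very different. We show that a toric, Hermitian, Poincar\'e-Einstein metric which is not anti-self-dual is determined by a sign, a concave piecewise affine function and one free function at infinity. We prove that all such data occur, subject to a sharp bound which is vacuous when $\det W^+<0$. This gives infinite-dimensional families of complete Einstein metrics on simply connected $4$-manifolds with any second Betti number.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Hermitian, Einstein metrics in dimension four can be studied through K\"ahler geometry. If $h$ is such a metric and its self-dual Weyl curvature $W^+$ is not identically zero, then $h=g/s^2$, where $g$ is a Bach-flat K\"ahler metric and $s$ is its scalar curvature (see \cite{d,ag}). Conversely, a Bach-flat K\"ahler metric gives an Einstein metric wherever $s\neq0$. On compact surfaces the only non-K\"ahler metrics which arise are the Page metric and the Chen-LeBrun-Weber metric (see \cite{clw,l1}).

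In \cite{osd}, Oliveira and Sena-Dias ask whether this construction of Derdzinski's produces new Einstein metrics on non-compact surfaces, and whether those are unique. For Ricci-flat metrics, the classification theorems in \cite{bg,li,osd} lead only to known examples. This paper is about negative Einstein constant. In that case $s$ can vanish along a hypersurface, which is then the conformal infinity of $h$.

The first place to look for examples is a compact surface on which $s$ changes sign. LeBrun proved the following.

\begin{thm}[LeBrun \cite{l1,l2}]\label{thmL}
Let $(M,g,J)$ be a compact, connected, Bach-flat K\"ahler surface. Then one of the following holds.
\begin{itemize}
\item The metric $g$ is K\"ahler-Einstein or scalar-flat.
\item We have $s>0$ and, up to scale, $g/s^2$ is the Page or the Chen-LeBrun-Weber metric.
\item The function $s$ changes sign, and $g/s^2$ is a complete Einstein metric with negative scalar curvature on each side of $\{s=0\}$.
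\end{itemize}
\end{thm}

Examples of the third kind were found on ruled surfaces by Hwang-Simanca \cite{hs} and T\o nnesen-Friedman \cite{tf}. The results of \cite{l2} leave open whether there are others, for instance on blow-ups of ruled surfaces. Our first theorem says that there are none. We assume no symmetry.

\begin{thm}\label{thm_main}
Let $(M,g,J)$ be a compact, connected, Bach-flat K\"ahler surface with non-constant scalar curvature. Then, up to scale and holomorphic isometry, one of the following holds.
\begin{itemize}
\item $M=\CP^2\sharp2\overline{\CP}^2$ and $g$ is conformal to the Chen-LeBrun-Weber metric.
\item $M=\bbP(\mO\oplus L)$, where $L$ is a line bundle of degree $k\geq1$ over a compact Riemann surface $\Sigma$ with $k\ne\chi(\Sigma)$, and $g$ is the explicit metric given by Equations (\ref{calabi}) and (\ref{calabi2}).
\end{itemize}
Each of these surfaces carries exactly one such metric, up to scale and automorphisms.
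\end{thm}

The Page metric corresponds to $\Sigma=\CP^1$ and $k=1$.

To find new Einstein metrics one must therefore keep only one side of $\{s=0\}$. A metric $h$ on the interior of a compact, connected $4$-manifold with boundary $X$ is \emph{Poincar\'e-Einstein} if $\Ric(h)=-3h$ and $r^2h$ extends to a smooth metric on $X$, where $r$ is a boundary defining function. We call it \emph{toric} if $X$ is simply connected and $h$ is invariant under an effective $\bbT^2$-action. For $\beta\in\bbR$ set
\begin{equation}\label{H}
H(y)=\frac{2}{y}+\frac{\beta y^2}{6}.
\end{equation}

\begin{defn}
A profile is a non-zero, concave, piecewise affine function $f:[0,\ell]\to\bbR$ with $f(0)=f(\ell)=0$. Let $z_1<\cdots<z_d$ be its break points and $m_0>\cdots>m_d$ its slopes. We say that $f$ is integral for $\beta$ if
$$
m_{i-1}-m_i=H(f(z_i)),\quad i=1,\cdots,d,\qquad\qquad \int_{z_i}^{z_{i+1}}H'(f(z))\,dz\in\bbZ,\quad i=1,\cdots,d-1.
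$$
\end{defn}

In Section (\ref{sec_f}) we associate to $(f,\beta)$ an explicit moment polygon with a distinguished edge $F$. For an integral profile the corresponding manifold is the linear plumbing of $d-1$ spheres with self-intersections $\int_{z_i}^{z_{i+1}}H'(f)\,dz-2$, and $F$ is the image of its boundary. Our boundary datum is a symplectic potential $v$ on the interval $F$. It describes the metric at infinity in the directions transverse to the Killing field $J\nabla s$.

\begin{thm}\label{thm_main2}
\begin{enumerate}
\item Let $h$ be a toric, Hermitian, Poincar\'e-Einstein metric with $W^+\not\equiv0$, and let $\beta=\pm1$ be the sign of $\det W^+$. Then $h$ determines an integral profile $f$, with $\max f=\max|s|$, and a symplectic potential $v$ on $F$. The triple $(\beta,f,v)$ determines $h$ up to equivariant isometry.
\item Conversely, let $\beta=\pm1$ and let $f$ be an integral profile with $\beta f^3<24$. Then for every symplectic potential $v$ on $F$ the triple $(\beta,f,v)$ comes from such a metric.
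\item The number $24$ is optimal. For each $y_0>24^{1/3}$ there is an integral profile with $\beta=1$ and $\max f=y_0$ which does not come from any such metric.
\end{enumerate}
\end{thm}

When $\det W^+<0$ the inequality in (2) is automatic, so the classification is complete. When $\beta=1$ and $\max f^3\geq24$ we prove uniqueness, but we do not determine which profiles occur.

\begin{cor}\label{cor_main}
A manifold carries a toric, Hermitian, Poincar\'e-Einstein metric with $\det W^+<0$ if and only if it is a ball or a linear plumbing of spheres with self-intersections at most $-3$. Such metrics with $\det W^+>0$ exist on the same manifolds, and also on the linear plumbings with self-intersections
$$
(-a_j,\cdots,-a_1,\,e,\,-b_1,\cdots,-b_k),\qquad e\geq-1,\quad a_1,b_1\geq2,\quad a_i,b_i\geq3\ \text{ for }i\geq2,
$$
where $j,k\geq0$. In every case the metrics depend on a free function of one variable.
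\end{cor}

Both theorems start from the same observation: at a critical point of $s$, the Einstein equation ties the value of $s$ to the weights of $J\nabla s$. On a compact surface we combine this with the integrality of intersection numbers and one K-stability inequality. On a toric surface with boundary it determines the moment polygon from the profile. We then solve Abreu's equation by deforming $\beta$ away from $0$, where there is an explicit solution.

The closest work to Theorem (\ref{thm_main2}) is that of Li-Liu \cite{ll1,ll2}. They use the reduction of the Einstein equation to a Toda-type equation (see \cite{l0,tod}) to pose a Dirichlet problem, and solve it on line bundles over curves of positive genus. Chang-Liu \cite{cl} recently solved such problems over the $2$-sphere, obtaining in particular anti-self-dual metrics on the ball. Our boundary datum is theirs. The new difficulties here are that $s$ may have any number of saddle points and that $J\nabla s$ need not be periodic.

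Calderbank-Singer \cite{cs} constructed explicit anti-self-dual Einstein metrics on the first family of plumbings in Corollary (\ref{cor_main}); see \cite{alr} for recent work on that case. Their metrics are the starting point of our continuity method, whose framework is Donaldson's \cite{do2}. The use of a piecewise affine function as a parameter follows \cite{cs} and \cite{bg}.

\section{Background}
\subsection{Conformally K\"ahler Einstein metrics}\label{sec_ck}
The facts in this subsection go back to \cite{d}; see also \cite{l2}. We write $\Delta=\tr\Hess$. Let $g$ be a K\"ahler metric on a connected surface and $y$ a non-constant function such that $K=J\nabla y$ is Killing and $\scal(g)=\beta y$. Where $y\ne0$, the metric $h=g/y^2$ has trace-free Ricci tensor $\Ric_0+2y^{-1}\Hess_0y$ and scalar curvature
$$
\kappa=\beta y^3+6y\Delta y-12|\nabla y|^2 .
$$
Since $K$ is Killing, $d\Delta y=-2\Ric(\nabla y,\cdot)$, and so
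$$
d\kappa=-12\,(y\Ric_0+2\Hess_0y)(\nabla y,\cdot).
$$
A trace-free, $J$-invariant, symmetric tensor with non-trivial kernel is zero. Therefore $\Ric(h)=-3h$ if and only if $\kappa\equiv-12$, that is
\begin{equation}\label{E}
\Delta y=\frac{2|\nabla y|^2}{y}-H(y).
\end{equation}
In this case $|\nabla y|=1$ where $y=0$, and
\begin{equation}\label{ricci}
\Ric(g)=\left(\frac{\beta y}{4}+\frac{\Delta y}{2y}\right)g-\frac2y\Hess y.
\end{equation}
The simple eigenvalue of $W^+(h)$ is $\beta y^3/6$. A Bach-flat K\"ahler metric with non-constant scalar curvature $s$ is of the above type, with $y=\beta s$ for $\beta=\pm1$, and has $\kappa$ constant.

\subsection{Toric K\"ahler surfaces}\label{sec_toric}
For more details see \cite{a1,do2}. Let $P$ be a compact convex polygon in the plane with coordinates $(y,x)$. For surfaces with boundary, $P$ lies in $\{y\geq0\}$ and has a distinguished edge $F\subset\{y=0\}$. For closed surfaces $F$ is empty.

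The other edges $E_0,\cdots,E_d$ are listed anticlockwise. Each is labelled by a vector $e_i=(m_i,n_i)$ pointing anticlockwise along it. The label defines a measure $d\sigma$ on $E_i$ for which $e_i$ has length one, and an affine function $l_i=m_ix-n_iy+\text{const}$ vanishing on $E_i$. The polygon is Delzant if $\det(e_{i-1},e_i)=1$ for consecutive edges and all these pairs span the same lattice. It then defines a toric surface, and the sphere over an edge $E_i$ disjoint from $F$ satisfies
\begin{equation}\label{selfint}
e_{i-1}+e_{i+1}=-(E_i\cdot E_i)\,e_i .
\end{equation}

A symplectic potential is a convex function $u$ such that $u-\sum l_i\log l_i$ is smooth on $P$ and $\det(\Hess u)\prod l_i$ is smooth and positive on $P$. A symplectic potential on $F$ is a function $v$ with $v''>0$ such that $v-\sum l_i\log l_i$ is smooth on $F$. In coordinates $(x_1,x_2)=(y,x)$ the metric is
$$
g=u_{ij}dx_i\,dx_j+u^{ij}d\theta_i\,d\theta_j,
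$$
with angles of period $4\pi$ in a lattice basis. Setting $w=1/\det\Hess u$, for invariant functions $\varphi$ we have
$$
\Delta\varphi=(u^{ij}\varphi_j)_i,\qquad \scal(u)=-(u^{ij})_{ij}=-\Delta\log w .
$$

We shall also use polygons which are not Delzant. Near any point of $P$, an affine change of coordinates turns the $l_i$ vanishing there into coordinate functions, and then $u$ defines a smooth K\"ahler metric on an open set of $\bbC^2$ (with boundary over $F$). We call these sets \emph{charts}. The maximum principle and elliptic estimates for functions on $P$ are always applied in charts.

We have $\Delta l_i=1$ along $E_i$. Hence, at the vertex $E_{i-1}\cap E_i$,
\begin{equation}\label{lapvertex}
\Delta y=\frac{m_i-m_{i-1}}{\det(e_{i-1},e_i)} .
\end{equation}
Write $\Theta=|\nabla y|^2=u^{11}$. For smooth $\varphi$ vanishing on $F$, integrating by parts twice gives
\begin{equation}\label{ibp}
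\int_Pu^{ij}\varphi_{ij}=\int_{\partial P\setminus F}\varphi\,d\sigma-\int_P\scal(u)\varphi-\int_F\Theta\,\varphi_y\,dx .
\end{equation}
By approximation, the right hand side is non-negative for convex piecewise affine $\varphi$ vanishing near $F$.

\subsection{Killing potentials on compact K\"ahler surfaces}\label{sec_weights}
References for this subsection are \cite{k,ow}. Let $s$ be a non-constant function on a compact, connected K\"ahler surface such that $K=J\nabla s$ is Killing. Either $K$ is periodic or its flow is dense in a $2$-torus. The minimum set and the maximum set of $s$ are each a point or a connected curve, and the latter can only happen if $K$ is periodic. All other critical points are isolated saddles.

At a critical point $p$, the \emph{weights} $a,b$ are twice the eigenvalues of $\Hess s$ as a Hermitian form. We put $c(p)=a+b=\Delta s(p)$.

From each saddle there is one ascending and one descending rational curve, swept out by gradient lines. Following these we obtain a \emph{chain} of curves from the minimum set to the maximum set. These curves are smooth, except possibly at an isolated extremum. The \emph{weight} $m>0$ of such a curve $C$ is the weight of $K$ on its normalisation. If $C$ has lower end $p$ and upper end $p'$, then
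\begin{equation}\label{c1}
c(p)-c(p')=m\,(c_1\cdot C).
\end{equation}
If moreover $C$ is smooth, with normal weights $b$ at $p$ and $b'$ at $p'$, then
\begin{equation}\label{CC}
C\cdot C=c_1\cdot C-2=\frac{b-b'}{m}.
\end{equation}

Suppose $K$ is periodic. We then measure weights in units of the weight $\tau$ of a generic orbit, so that they are integers. A curve of a chain which meets a fixed curve has weight $1$. At an isolated extremum the two weights are coprime, and the only curves of weight greater than $1$ through it are coordinate axes. Localisation gives
\begin{equation}\label{loc}
\sum_{\text{isolated }p}\frac1{a(p)b(p)}=\sum_{\text{fixed curves }\Sigma}\Sigma\cdot\Sigma .
\end{equation}
If the maximum is isolated and $0$ is a regular value in the image of $s$, the Duistermaat-Heckman formula for the area of the reduced space gives
\begin{equation}\label{DH}
\sum_{s(p)>0}\frac{s(p)}{a(p)b(p)}>0 .
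\end{equation}

\section{Compact surfaces on which $s$ changes sign}\label{sec_compact}
Let $(M,g,J)$ be as in the third case of Theorem (\ref{thmL}), scaled so that $\kappa=-12$. The goal of this section is to prove the following.

\begin{prop}\label{prop_ruled}
The minimum and maximum sets of $s$ are curves, and $s$ has no other critical points.
\end{prop}

We apply Subsection (\ref{sec_ck}) with $y=s$ and $\beta=1$. There are no critical points on $\{s=0\}$, and Equation (\ref{E}) gives
\begin{equation}\label{cH}
c(p)=-H(s(p))
\end{equation}
at every critical point. The function $H$ decreases on $(-\infty,0)$. On $(0,\infty)$ it is positive, decreases up to $s_*=6^{1/3}$ and then increases. Since $c>0$ at the minimum, $c$ is positive and strictly increasing with $s$ among the critical points with $s<0$.

We call a saddle negative or positive according to the sign of $s$. At a saddle, $c$ is the weight of the curve above minus the weight of the curve below. So the weights along a chain increase strictly towards the curve which crosses $\{s=0\}$, from both sides. We call it the \emph{crossing curve} $C$ and denote its weight by $m$. Its neighbours below and above, when they exist, are $C_-$ and $C_+$, with weights $m_-$ and $m_+$.

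By Equations (\ref{c1}) and (\ref{cH}), a curve of a chain lying in $\{s<0\}$ has $c_1\leq-1$. If it has weight $\mu$ and the next curve up has weight $\mu'$, then $\mu'-\mu$ is at least $\mu$ plus the value of $c$ at its lower end. Thus
\begin{equation}\label{double}
\mu'>2\mu\quad\text{at every negative saddle.}
\end{equation}

\begin{lemma}\label{lemma_chain}
Suppose a chain contains a negative saddle, and let $j$ be its number of positive saddles. Then the maximum of $s$ is isolated, $j\leq2$ and $m_-<H(\max s)$. The $j$ curves above $C$ have weights $m-m_-,\cdots,m-jm_-$. If $j\geq1$ then $C\cdot C=-1$. If $j=2$ then $C_+\cdot C_+=-2$.
\end{lemma}
\begin{proof}
Suppose $j=0$. If $C$ ended on a fixed curve, we would have $C\cdot C=-m_-/m\notin\bbZ$. So the maximum is isolated, and $m_-<m<H(\max s)$.

Suppose $j\geq1$. Then $C\cdot C=-(m_-+m_+)/m$ lies strictly between $-2$ and $0$. Hence it is $-1$ and $m=m_-+m_+$. By Equation (\ref{double}), $m_-<m_+$. The value of $H$ at the lower end of $C_+$ is $m-m_+=m_-$, so its value at the upper end is $m_-+m_+(c_1\cdot C_+)$. This is positive, and therefore $c_1\cdot C_+\geq0$. If $C_+$ ends at an isolated maximum we are done, with $j=1$.

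Now observe that a curve going up from a positive saddle to a saddle or to a fixed curve has self-intersection less than $-1$ by Equation (\ref{CC}), and so has $c_1\leq0$. In the remaining case we thus have $c_1\cdot C_+=0$, and $H=m_-$ at both ends of $C_+$. In particular the upper end has $s>s_*$. It is not on a fixed curve, where $H$ would be $m_+$. So it is a saddle, and the next curve has weight $m_+-m_-$. That curve lies where $H$ increases, so it has $c_1>0$. By the observation it ends at an isolated maximum, and $H(\max s)>m_-$.
\end{proof}

\begin{lemma}\label{lemma_curve}
If the minimum set is a curve $\Sigma$, then the maximum set is a curve and there are no saddles.
\end{lemma}
\begin{proof}
Every chain contains a negative saddle. Otherwise $C$ would join $\Sigma$ to a positive saddle and $C\cdot C=-m_+/m\notin\bbZ$. By Lemma (\ref{lemma_chain}), it is enough to rule out an isolated maximum. Suppose there is one, with weights $(-p,-q)$ in units of $\tau$.

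Then $\Sigma$ is a sphere. By Equation (\ref{ricci}) the Ricci curvature tangent to $\Sigma$ is $s/6-1/s^2<0$, so $\Sigma\cdot\Sigma\leq-3$. Equation (\ref{loc}) gives
$$
\sum_{\text{saddles}}\frac1{|ab|}=\frac1{pq}-\Sigma\cdot\Sigma>3 .
$$
Consider a chain, and let $\mu=m-jm_-$ be the weight of its top curve.
\begin{itemize}
\item Suppose $\mu\geq2$. The positive saddles contribute $j/(\mu m)\leq1/4$ to the sum. By Equation (\ref{double}) the negative saddles contribute at most $\frac13(1+\frac14+\frac1{16}+\cdots)=\frac49$. The total is less than $1$.
\item Suppose $\mu=1$. Since $m=1+jm_->2m_-$, we have $j=2$. Then $c=m_-+1$ at the upper end of $C_-$, so $c\leq1$ at its lower end. This end must lie on $\Sigma$, and so $m_-=1$. The weights of the chain are $1,3,2,1$ from the bottom up, and it contributes exactly $1$.
\end{itemize}
So there are at least four chains. Let $N$ be the number of those of the second kind. Then $N\geq4$, $N\geq3$ or $N\geq2$, according to whether none, one or both of $p,q$ exceed $1$.

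On a chain of the second kind, the positive saddles lie at the two levels $s_1>s_2>0$ where $H=\tau$. These satisfy $s_1^2+s_1s_2+s_2^2=6\tau$. We have
$$
3(3s_1+s_2)^2-16(s_1^2+s_1s_2+s_2^2)=(s_1-s_2)(11s_1+13s_2)>0,
$$
so that $s_1/2+s_2/6>\frac{2}{3\sqrt3}\sqrt{6\tau}$. Also $H(\max s)=\tau(p+q)$ gives $\max s<\sqrt{6\tau(p+q)}$. Equation (\ref{DH}) now yields
$$
N<\frac{3\sqrt3}{2}\,\frac{\sqrt{p+q}}{pq}.
$$
In the three cases the right hand side is less than $4$, $3$ and $2$ respectively. This is a contradiction.
\end{proof}

It remains to rule out an isolated minimum. We first reduce to the toric case; compare \cite{k,ow}.

\begin{lemma}\label{lemma_toric}
If the minimum is isolated, then $g$ is toric and $K$ lies in the Lie algebra of the torus.
\end{lemma}
\begin{proof}
We may assume that $K$ is periodic. In this proof we also count as a chain a single curve of weight greater than $1$ joining the two extrema. We claim that there are at most two chains.

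If the maximum set is a curve, there are no negative saddles by Lemma (\ref{lemma_chain}). So each chain leaves the minimum along its crossing curve, which has weight greater than $1$ and is therefore an axis.

Suppose both extrema are isolated, with weights $(-p,-q)$ and $(p',q')$. By Equation (\ref{loc}),
$$
\sum_{\text{saddles}}\frac1{|ab|}=\frac1{pq}+\frac1{p'q'} .
$$
In a chain with weights $\mu_1,\cdots,\mu_k$, where $k\geq2$, each interior $\mu_i$ divides $\mu_{i-1}+\mu_{i+1}$. By induction, its contribution $\sum1/(\mu_i\mu_{i+1})$ is a positive integer multiple of $1/(\mu_1\mu_k)$.

Given three chains, one has bottom weight $1$ and one has top weight $1$. If these can be chosen distinct, they contribute at least $1/(pq)$ and $1/(p'q')$, so equality holds. Then these two chains contain all the saddles and all the axes of weight greater than $1$, and there is no third chain. Otherwise one chain has both end weights equal to $1$, and the other two have all end weights greater than $1$. Then the left hand side is at least $1$ and the right hand side at most $1/3$. The claim follows.

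Now blow up the isolated extrema equivariantly until both are replaced by curves. We obtain a surface ruled over $\CP^1$ with at most two reducible fibres. It comes from a Hirzebruch surface by blowing up fixed points in two fibres, so it is toric, and so is $M$. By Calabi's theorem \cite{c}, the identity component of the isometry group of the extremal metric $g$ is a maximal compact subgroup of the identity component of the automorphism group. It therefore contains a $2$-torus, and this contains the flow of $K$ because $K$ is central.
\end{proof}

The next lemma holds for any compact extremal toric surface.

\begin{lemma}\label{lemma_zero}
An isolated minimum of $s$ cannot lie on an invariant curve of self-intersection zero.
\end{lemma}
\begin{proof}
The two edges adjacent to such a curve are parallel. In lattice coordinates we can write $P=\{0\leq x_1\leq a,\ 0\leq x_2\leq\lambda(x_1)\}$ with $\lambda$ concave, the curve being $\{x_2=0\}$. Apply Equation (\ref{ibp}) to the convex function $\varphi=x_2-\lambda(x_1)/2$.

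The integral of $\varphi$ over each of the two parallel edges is zero. On $\{x_2=0\}$ we have $\varphi=-\lambda/2$ and $d\sigma=dx_1$. On the graph of $\lambda$ we have $\varphi=\lambda/2$ and $d\sigma\leq dx_1$. So the boundary integral is at most zero. Since $s$ is affine,
$$
0\geq\int_Ps\varphi=\frac1{12}\frac{\partial s}{\partial x_2}\int_0^a\lambda^3\,dx_1 .
$$
An isolated minimum on $\{x_2=0\}$ would require $\partial s/\partial x_2>0$.
\end{proof}

\begin{proof}[Proof of Proposition (\ref{prop_ruled})]
By Lemma (\ref{lemma_curve}) it suffices to get a contradiction from an isolated minimum. By Lemma (\ref{lemma_toric}) we have a moment polygon, whose boundary has two sides going from the minimum to the maximum set. We use the notation above for the first side and primes for the second.

We begin with a remark.
\begin{itemize}
\item[$(*)$] If an edge joins the minimum to a positive saddle, then the other edge at the minimum has strictly larger weight.
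\end{itemize}
Indeed, suppose the edge has weight $m$ and the other has weight $b\leq m$. Its self-intersection $(b-m_+)/m$ lies strictly between $-1$ and $1$, which contradicts Lemma (\ref{lemma_zero}).

\emph{Suppose there are no negative saddles.} Then $C$ and $C'$ meet at the minimum, and we may assume $m\geq m'$. By $(*)$, $C$ reaches the maximum set. Choose lattice coordinates in which $C$ and $C'$ leave the minimum along $(1,0)$ and $(0,1)$. Every other edge has weight less than $m'$, where a fixed edge has weight $0$.

The edge following $C$ has direction $(-k,1)$ and weight $km-m'\geq0$, which forces $k=1$. Any edge between this one and $C'$ would have as direction a positive integer combination of $(-1,1)$ and $(0,-1)$, and hence weight at least $m'$. So the polygon is a triangle and $M=\CP^2$. But extremal metrics on $\CP^2$ have constant scalar curvature.

\emph{Suppose the first side has a negative saddle.} By Lemma (\ref{lemma_chain}) the maximum is a vertex. Let $e$ and $e'$ be the primitive vectors descending from it along the two sides, with weights $p$ and $q$. Let $\tilde e$ be the primitive descending vector of $C_-$. By Lemma (\ref{lemma_chain}) and Equation (\ref{selfint}), the descending vectors of the first side begin with
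$$
e,\ e+\tilde e,\ \cdots,\ e+j\tilde e,\ \tilde e ,
$$
and $\tilde e=e'+ke$ for an integer $k$. From $0<m_-=q+kp<H(\max s)=p+q$ we get $k\leq0$, and $k=0$ if $q\leq p$. Since $C_-\cdot C_-\leq-3$, the boundary continues after $C_-$ in the direction
\begin{equation}\label{next}
n\tilde e-e,\qquad n=-C_-\cdot C_--j\geq1 .
\end{equation}
There are two cases.
\begin{itemize}
\item The second side has no negative saddle. Then $m'\geq q\geq m_-$, and $c>m'$ at the minimum. A saddle at the lower end of $C_-$ would have $c<m_-$, which is impossible because $c$ increases with $s$. So $C_-$ meets $C'$ at the minimum, and Equation (\ref{next}) gives $m'=p-nm_-$. Hence $q<p$ and $\tilde e=e'$. Adjacent edges are not parallel, so $C'$ is not the top edge of its side. It therefore ends at a positive saddle, and $m_-\leq m'$ contradicts $(*)$.

\item The second side also has a negative saddle. By symmetry we may assume $p\leq q$, so that the descending vector of $C_-'$ is $e$. Traverse the boundary from $C_-$ to $C_-'$ through the minimum. All these edges have self-intersection at most $-3$. By Equation (\ref{selfint}), the determinants of $\tilde e$ with their successive directions are $0,1,\cdots$ in absolute value and increase strictly. The last direction is $-e$, and $|\det(\tilde e,e)|=1$. So $C_-'$ is adjacent to $C_-$, and Equation (\ref{next}) gives $n\tilde e=0$, which is absurd.\qedhere
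\end{itemize}
\end{proof}

\section{The profile of a toric Poincar\'e-Einstein metric}\label{sec_f}
We turn to surfaces with boundary. The first point is that the K\"ahler metric is always a compactification.

\begin{lemma}\label{lemma_extend}
Let $h$ be a Hermitian, Poincar\'e-Einstein metric on $X$ with $W^+\not\equiv0$. Then $g=s^2h$ and $J$ extend smoothly to $X$, and $|s|$ is a boundary defining function.
\end{lemma}
\begin{proof}
By \cite{d}, $s$ has no zeros in the interior. The Weyl tensor of $\bar g=r^2h$ vanishes along $\partial X$, as one sees from the Fefferman-Graham expansion. So $|W^+|_h=O(r^3)$, and $r/|s|$ is bounded below.

The K\"ahler form $\omega$ is a conformal Killing form for $g$. By conformal invariance, $(r/|s|)^3\omega$ is one for $\bar g$. Such forms prolong to parallel sections for a linear connection built from $\bar g$ (see \cite{se}), so this form extends smoothly to $X$. Its $\bar g$-norm is a constant multiple of $r/|s|$. Hence $r/|s|$ is smooth and positive on $X$.
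\end{proof}

Suppose now that $h$ is toric. Set $y=|s|$ and let $\beta$ be the sign of $s$. The torus preserves $g$ and $J$, and its action is Hamiltonian because $X$ is simply connected. The invariant Killing potential $y$ is an affine function of the moment map. On the interior of $X$ the moment map is proper into the half-plane $\{y>0\}$, so it has convex image and connected fibres (see \cite{lmtw}). We are therefore in the setting of Subsection (\ref{sec_toric}), with $P$ Delzant.

\begin{defn}
A solution on a labelled polygon $P$ is a symplectic potential $u$ with $\scal(u)=\beta y$ and $\kappa\equiv-12$.
\end{defn}

If $P$ carries a solution, then Equations (\ref{E}) and (\ref{lapvertex}) give
\begin{equation}\label{vertex}
m_{i-1}-m_i=\det(e_{i-1},e_i)\,H(y)\qquad\text{at the vertex }E_{i-1}\cap E_i .
\end{equation}
Also $\Theta=1$ on $F$, so Equation (\ref{ibp}) with $\varphi=y$ gives
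\begin{equation}\label{balance}
\int_{\partial P\setminus F}y\,d\sigma=\beta\int_Py^2+|F| .
\end{equation}
At a highest vertex $m_{i-1}>m_i$, so $12+\beta y^3>0$ on all of $P$. Parametrise $\partial P\setminus F$ by its $d\sigma$-length $z\in[0,\ell]$ and write it as $(f(z),x(z))$. The slopes of $f$ are the $m_i$, so $f$ is a profile by Equation (\ref{vertex}). It turns out that $f$ determines $P$.

\begin{lemma}\label{lemma_polygon}
Equations (\ref{vertex}) and (\ref{balance}) hold if and only if $\beta f^3>-12$ and, after a change of coordinates $x\mapsto x+c_1y+c_2$,
\begin{equation}\label{polygon}
x(z)=\int_0^z\left(\frac1{H(f)}-f'q\right),\qquad q(z)=\int_0^z\left(\frac1H\right)'(f).
\end{equation}
For any profile with $-12<\beta f^3<24$, these formulas define a convex labelled polygon $P(f,\beta)$. A polygon given by Equation (\ref{polygon}) is Delzant if and only if $f$ is integral, and then $E_i\cdot E_i=\int_{z_i}^{z_{i+1}}H'(f)-2$.
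\end{lemma}
\begin{proof}
Assume $\beta f^3>-12$. On the edges where $f'\neq0$ define $q$ by $x'=1/H(f)-f'q$. Since $x'$ and $f'$ are constant on each edge, $q'=(1/H)'(f)$. At a vertex between two such edges, Equation (\ref{vertex}) says exactly that $q$ is continuous. At the ends of an edge with $f'=0$ it says that $x'=1/H(f)$ on that edge. Across such an edge we extend $q$ with $q'=(1/H)'(f)$, allowing one jump $\vartheta$. If there is no such edge we put $\vartheta=0$.

Let $\Phi=y+\beta y^4/12$, so that $\Phi/H=y^2/2$. By Stokes' theorem and integration by parts,
$$
|F|+\beta\int_Py^2=\int_0^\ell\Phi'(f)x'=\int_0^\ell\left(\frac\Phi H\right)'(f)+\vartheta\,\Phi(\max f)=\int_0^\ell f+\vartheta\,\Phi(\max f).
$$
So, given Equation (\ref{vertex}), Equation (\ref{balance}) means $\vartheta=0$. This proves the first statement.

Given a profile, the curve (\ref{polygon}) turns left at each vertex. It therefore bounds a convex polygon with an edge in $\{y=0\}$ as soon as $x(\ell)>x(0)$. But
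$$
x(\ell)-x(0)=\int_0^\ell\left(\frac yH\right)'(f)=\int_0^\ell\frac{6f(24-\beta f^3)}{(12+\beta f^3)^2}>0 .
$$

Finally, $\det(e_{i-1},e_i)=1$ is the first integrality condition. When it holds, $e_i-e_{i-1}$ is the value of $H(f)\,(-1,q)$ at $z_i$. Along $E_i$ this vector has $z$-derivative $-H'(f)e_i$. Hence $e_{i+1}-2e_i+e_{i-1}=-\big(\int_{z_i}^{z_{i+1}}H'(f)\big)e_i$, and we conclude using Equation (\ref{selfint}).
\end{proof}

Next we introduce the coordinates $(y,\eta)$, where $\eta=u_x$. They identify the interior of $P$ with $(0,\max y)\times\bbR$ and put $g$ in LeBrun's form \cite{l0}. Let $b=1/u_{xx}$, so that $\Theta=w/b$ and $b=\partial x/\partial\eta$. In these coordinates
$$
\Delta\varphi=\frac{(w\varphi_y)_y+\varphi_{\eta\eta}}{b},\qquad\Delta y=\frac{w_y}b,
$$
and $\scal(u)=\beta y$ becomes
\begin{equation}\label{toda0}
(\log w)_{\eta\eta}+w_{yy}=-\beta yb .
\end{equation}
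The following lemma trades the Einstein equation for a boundary value problem for Abreu's equation. Along $F$ it is the second boundary value problem in the sense of \cite{tw}.

\begin{lemma}\label{lemma_kappa}
Suppose $P$ satisfies Equation (\ref{vertex}). If $\scal(u)=\beta y$ and $\Theta=1$ on $F$, then $u$ is a solution.
\end{lemma}
\begin{proof}
Set $\mathcal{M}\varphi=\varphi_{\eta\eta}+(w\varphi)_{yy}$. The function $G=x\eta-u$ has $G_{\eta\eta}=b$ and $G_{yy}=-1/\Theta$, so $\mathcal{M}(1/\Theta)=0$. Using this and Equation (\ref{toda0}),
$$
\mathcal{M}\left(\frac{\beta y^3}{\Theta}\right)=6\beta y(yb)_y=\mathcal{M}\big(12-6y(\log w)_y\big).
$$
The difference of the two arguments is $\kappa/\Theta$, so $\mathcal{M}(\kappa/\Theta)=0$. Together with $\mathcal{M}(1/\Theta)=0$ this gives
$$
\Delta\kappa+\Theta^{-1}\big\langle(\Delta y)\nabla y-2\nabla\Theta,\nabla\kappa\big\rangle=0 .
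$$
By continuity this holds in charts wherever $\Theta\neq0$. So $\kappa$ attains its extrema on $F$ or on $\{\Theta=0\}$. On $F$ we have $\kappa=-12\Theta=-12$. The set $\{\Theta=0\}$ consists of the vertices off $F$ and possibly one edge, along which $y$ and $\Delta y$ are constant. There $\kappa=-12$ by Equations (\ref{lapvertex}) and (\ref{vertex}).
\end{proof}

For $\beta=0$ there is an explicit solution. It is the Calderbank-Pedersen metric \cite{cp} used in \cite{cs}, written in the action-angle form of Joyce's ansatz from \cite{do,as}.

\begin{lemma}\label{lemma_start}
For every profile $f$ there is a solution on $P(f,0)$.
\end{lemma}
\begin{proof}
Write $f(z)=A+Bz-\sum a_i|z-z_i|$, where $a_i>0$ and $|B|<\sum a_i$. For $\rho\geq0$ put $r_i=\sqrt{\rho^2+(z-z_i)^2}$ and
$$
y=A+Bz-\sum a_ir_i,\qquad x=\frac12\Big(Az+\sum a_iz_ir_i\Big)+\frac{B\rho^2}4 .
$$
Then $2x_z=y-zy_z-\rho y_\rho$ and $2x_\rho=\rho y_z-zy_\rho$. On $\rho=0$ this agrees with Equation (\ref{polygon}), up to a constant. The set $\Omega=\{\rho\geq0,\,y\geq0\}$ is compact and convex. Since $y_\rho/\rho=-\sum a_i/r_i<0$, on $\Omega$ we have
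$$
N:=\frac2\rho(y_zx_\rho-y_\rho x_z)=y_z^2+y_\rho^2-\frac{yy_\rho}\rho>0 .
$$
Give $\Omega$ the coordinates $(z,\rho^2)$ away from the points $(z_i,0)$, and the coordinates $r_i\pm(z-z_i)$ near these points. Then $(y,x)$ is a local diffeomorphism of surfaces with corners. It maps $\partial\Omega$ bijectively to $\partial P$, so it is a diffeomorphism onto $P$.

The forms
$$
d\xi=-\frac2\rho(x_zd\rho-x_\rho dz),\qquad d\eta=\frac2\rho(y_zd\rho-y_\rho dz)
$$
are exact. Indeed $\xi$ and $\eta$ are linear combinations of $z$ and the $\log(r_i\pm(z-z_i))$. We have
$$
dy\otimes d\xi+dx\otimes d\eta=N(dz^2+d\rho^2).
$$
So $(\xi,\eta)$ is the gradient of a convex function $u$, and $w=\rho^2/4$. In the above coordinates $\rho^2/\prod l_i$ is smooth and positive, and $(\xi,\eta)-\sum(-n_i,m_i)\log l_i$ is smooth. Thus $u$ is a symplectic potential.

Finally $\Delta\varphi=((\rho\varphi_z)_z+(\rho\varphi_\rho)_\rho)/(\rho N)$. This gives $\scal(u)=-\Delta\log w=0$ and $\Delta y=2y_\rho/(\rho N)$. Since $\Theta=(y_z^2+y_\rho^2)/N$, we get $\kappa=6y\Delta y-12\Theta=-12$.
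\end{proof}

\section{A priori estimates}\label{sec_est}
Fix a profile $f$ and put $y_0=\max f$. Let $\beta$ range over a compact interval on which $-12<\beta y_0^3<24$, and let $v$ range over a $C^\infty$-compact family of potentials on the edge $F$ of $P=P(f,\beta)$. Constants in this section depend only on these data.

\begin{prop}\label{prop_est}
Let $u$ be a solution on $P$ with $u|_F=v$. After adding a multiple of $y$ to $u$, the function $u-\sum l_i\log l_i$ is bounded in $C^k(P)$ for every $k$, and $\det(\Hess u)\prod l_i$ is bounded below by a positive constant.
\end{prop}

In the coordinates $(y,\eta)$, Equation (\ref{E}) reads
\begin{equation}\label{mono}
w_y-\frac{2w}y=-Hb<0 .
\end{equation}
Eliminating $b$ from Equation (\ref{toda0}) we obtain the Toda-type equation
\begin{equation}\label{toda}
(\log w)_{\eta\eta}+\mL w=0,\qquad\mL=\partial_y^2+\frac{6\beta y}{12+\beta y^3}(2-y\partial_y).
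\end{equation}
The kernel of $\mL$ is spanned by $24y-\beta y^4$ and $6-\beta y^3$. Because $\beta y_0^3<24$, adding a small multiple of the second function to the first gives a function $\zeta$ with $\mL\zeta=0$ and $\zeta>0$ on $[0,y_0]$. This is where the upper bound on $\beta y_0^3$ is needed.

\begin{lemma}\label{lemma_tail}
There are $C,\delta>0$ such that
$$
T(y,\eta):=\int_\eta^\infty w\,d\eta\leq Ce^{-\delta\eta},\qquad\int_{-\infty}^\eta w\,d\eta\leq Ce^{\delta\eta}.
$$
\end{lemma}
\begin{proof}
We prove the first inequality; the second is symmetric. Let $x=x_+(y)$ be the part of $\partial P$ where $\eta=+\infty$, and let $\mu(y)=|m_i|$ for its edge at height $y$. Away from the heights of the vertices, $w$ is $e^{-\eta/\mu}$ times a smooth positive function of $(y,e^{-\eta/\mu})$. Integrating Equation (\ref{toda}) gives
\begin{equation}\label{LT}
\mL T=(\log w)_\eta+\frac1{\mu(y)} .
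\end{equation}
By Equation (\ref{mono}), $T_y=2T/y-H\cdot(x_+-x)$. So $T$ is $C^1$, and at the height of a vertex Equation (\ref{LT}) holds for one-sided derivatives.

Take $\delta<1/\max|m_i|$, and choose $C$ so that $Q=T/\zeta-Ce^{-\delta\eta}\leq0$ at $y=0$. This is possible because $w=1/v''$ there. Since $T=\int_x^{x_+}\Theta\,dx$, the function $T$ is bounded and tends to zero uniformly as $y\to y_0$ or $\eta\to+\infty$. So if $Q$ is positive somewhere, it has an interior maximum. At that point $\mL T\leq0$, because $\mL\zeta=0$. The conditions $Q_\eta=0$ and $Q_{\eta\eta}\leq0$ give $(\log w)_\eta\geq-\delta$. This contradicts Equation (\ref{LT}).
\end{proof}

\begin{lemma}\label{lemma_strip}
There is $\epsilon_0>0$ such that Proposition (\ref{prop_est}) holds on $P\cap\{y\leq2\epsilon_0\}$.
\end{lemma}
\begin{proof}
Fix $\epsilon<1/2$ below the heights of the vertices off $F$, and so small that $\zeta_1=1-y^2$ satisfies $\mL\zeta_1\leq-1$ on $[0,\epsilon]$. Let $w_0=w(0,\cdot)$ and $V=w/w_0$. Then
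\begin{equation}\label{V}
\Delta_0\log V+\mL V=R,\qquad V|_{y=0}=1,
\end{equation}
where $\Delta_0=w_0^{-1}\partial_\eta^2$ and $R=-\Delta_0\log w_0$. Near $\eta=+\infty$, regard $e^{-\eta/\mu}$ as the square of the radius in a plane, and similarly near $\eta=-\infty$. Then $\Delta_0$ is a smooth elliptic operator on rotation-invariant functions on $S^2$, the function $R$ is smooth, and $V$ is smooth and positive on $S^2\times[0,\epsilon]$. Both $\Delta_0$ and $R$ are determined by $v$.

\emph{We first bound $V$ at $y=\epsilon$.} Let $\chi(y)\geq0$ be smooth, with support in $(\epsilon/2,\epsilon)$ and integral $1$. Set $\Lambda(\eta)=\int\chi\log V\,dy$. For $\eta\geq0$, Equation (\ref{LT}) gives $(\log V)_\eta=\mL T+O(e^{-\delta\eta})$. Integrating by parts in $y$ and using Lemma (\ref{lemma_tail}), we get $|\Lambda'|\leq Ce^{-\delta|\eta|}$. The same holds for $\eta\leq0$. So $\Lambda$ has bounded oscillation.

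By Equation (\ref{mono}), $V/y^2$ decreases in $y$, so
$$
V(\epsilon,\eta)\leq4e^{\Lambda(\eta)}\leq16\,V(\epsilon/2,\eta).
$$
Since $\int_0^\infty V(\epsilon/2,\eta)w_0\,d\eta=T(\epsilon/2,0)\leq C$, it follows that $\Lambda\leq C$ and $V(\epsilon,\cdot)\leq C$.

\emph{Next we bound $V$ near $y=0$.} At an interior maximum of $V/\zeta_1$, Equation (\ref{V}) gives $V/\zeta_1\leq-R$. So $V\leq C$ for $y\leq\epsilon$. For the lower bound let $V_1=(1-y/\epsilon_1)^2$, with $\epsilon_1<\epsilon$ so small that $\mL V_1\geq\max R$ on $[0,\epsilon_1]$. At a negative interior minimum of $(V-V_1)/\zeta_1$ we would have $\Delta_0\log V\geq0$ and $\mL V>\mL V_1\geq R$, which is impossible. So $V\geq1/4$ for $y\leq\epsilon_1/2$.

Equation (\ref{V}) is now a uniformly elliptic equation in divergence form for $\log V$, with zero boundary values. The De Giorgi-Nash and Schauder estimates bound all derivatives of $\log V$ for $y\leq\epsilon_1/4$. By Equation (\ref{mono}),
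$$
\frac1\Theta=\frac{12-6y(\log V)_y}{12+\beta y^3}.
$$
Hence $1/2\leq\Theta\leq2$ on a strip $y\leq2\epsilon_0$, with bounds on all derivatives.

\emph{Finally we recover $u$.} We have $b=w_0V/\Theta$. The defining function of the edge at $\eta=+\infty$ is $l=\mu\int_\eta^\infty b\,d\eta$. So $(y,e^{-\eta/\mu})\mapsto(y,l)$ is a diffeomorphism with uniform bounds. In the affine coordinates $(y,l)$ this controls the $l$-derivative of $\tilde u=u-l\log l$ together with all its derivatives, and it bounds $w/l$ above and below. The remaining second derivative is $\tilde u_{yy}=1/\Theta+\tilde u_{yl}^2/u_{ll}$. The same argument applies from the other edge. As $u|_F=v$, only a multiple of $y$ is left uncontrolled.
\end{proof}

The rest of $P$ contains all the zeros of $K$, where Equation (\ref{toda}) is singular. There we work with the K\"ahler metric itself.

\begin{proof}[Proof of Proposition (\ref{prop_est})]
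Normalise $u$ as in Lemma (\ref{lemma_strip}). By convexity $u\geq-C$ on $P$. Let $\hat u=y\log y+\sum l_i\log l_i$ be Guillemin's potential for $P$, with $F$ also regarded as a labelled edge. Its metric $\hat g$ has bounded geometry in its charts.

Let $\phi$ and $\hat\phi$ be the Legendre transforms of $u$ and $\hat u$. We compare $g$ and $\hat g$ holomorphically, by identifying the points at which $u$ and $\hat u$ have the same gradient. The functions $\psi=\phi-\hat\phi$ and $t=\frac12\tr_g\hat g$ are smooth in charts, and $\Delta\psi=2-t$. The vector field $\nabla y$ is also the $\hat g$-gradient of the first moment coordinate $\hat y$ of $\hat g$. Hence $\langle\nabla y,\nabla\psi\rangle=y-\hat y$, and the Lie derivative of $\hat g$ along $\nabla y$ is bounded with respect to $\hat g$.

We work on $P'=P\cap\{y\geq\epsilon_0\}$. All quantities below are bounded on $\{y=\epsilon_0\}$ by Lemma (\ref{lemma_strip}). Let $\mD=\Delta-\frac2y\langle\nabla y,\nabla\,\cdot\,\rangle$. Equation (\ref{E}) provides two barriers on $P'$:
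\begin{equation}\label{barriers}
\mD y=-H\leq-C^{-1},\qquad\Delta\frac1y=\frac H{y^2}\geq C^{-1}.
\end{equation}
\begin{itemize}
\item Since $K$ is Killing for $h$ and $\Ric(h)<0$, the function $|K|_h^2=\Theta/y^2$ is subharmonic for $h$. So $\Theta\leq C$, and then $|\Delta y|\leq C$ by Equation (\ref{E}).

\item We have $|\mD\psi+t|\leq C$. Thus $\mD(\psi+C'y)<0$ for large $C'$, and $\psi\geq-C$. Also $\psi\leq\max(\hat u-u)\leq C$.

\item The Chern-Lu inequality \cite{lu} reads $\Delta\log t\geq t^{-1}\langle\Ric(g),\hat g\rangle-Ct$. Differentiating $t$ along $\nabla y$ gives $\langle\nabla y,\nabla t\rangle=-\langle\Hess y,\hat g\rangle+O(t)$. So the Hessian term in Equation (\ref{ricci}) is exactly absorbed by the first order part of $\mD$, and
$$
\mD\log t\geq-C-Ct .
$$
The maximum principle for $\log t-(C+1)\psi$ now bounds $t$.

\item The Laplacian of $\log(d\mathrm{vol}_g/d\mathrm{vol}_{\hat g})$ is $\tr_g\Ric(\hat g)-\beta y$, which is bounded. Using the second barrier in Equation (\ref{barriers}), this function is bounded above and below.
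\end{itemize}
So $g$ is uniformly equivalent to $\hat g$ on $P'$. Since $|\nabla y|\leq C$, each point with $y\geq2\epsilon_0$ has a holomorphic coordinate ball of definite size over $P'$.

On such a ball, $\log\det g_{i\bar j}$ satisfies a uniformly elliptic equation with right hand side a constant multiple of $\beta y$. It is bounded in $C^\alpha$ by the Krylov-Safonov estimate. A solution of the complex Monge-Amp\`ere equation with bounded Laplacian and positive H\"older right hand side satisfies an interior $C^{2,\alpha'}$ estimate (see \cite{w}), so $g$ is bounded in $C^{\alpha'}$. As $y$ is a first derivative of the K\"ahler potential, Schauder estimates give bounds on all derivatives. Taking Legendre transforms and using Lemma (\ref{lemma_strip}) finishes the proof.
\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of Theorem (\ref{thm_main})}
By Theorem (\ref{thmL}) we may assume that $s$ changes sign. By Proposition (\ref{prop_ruled}), $K$ generates a $\bbC^*$-action whose fixed set consists of two curves. Hence $M=\bbP(\mO\oplus L)$ over a compact Riemann surface $\Sigma$, and we may take $k=\deg L\geq0$. If $k=0$, every K\"ahler class contains a local product metric of constant scalar curvature. The Futaki invariant then vanishes and $s$ is constant. So $k\geq1$.

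By the classification of extremal metrics on geometrically ruled surfaces (see \cite{acgt}), $g$ is given, up to automorphisms, by Calabi's ansatz
\begin{equation}\label{calabi}
g=r\,g_\Sigma+\frac{r\,dr^2}{U(r)}+\frac{U(r)}r\,\theta^2,\qquad r_-\leq r\leq r_+ .
\end{equation}
Here $g_\Sigma$ has area $4\pi k$ and constant scalar curvature $\chi(\Sigma)/k$, and $\theta$ is a connection form of period $4\pi$ with $d\theta=\omega_\Sigma$. The polynomial $U=\sum_{i=0}^4U_ir^i$ satisfies
$$
2U_2=\chi(\Sigma)/k,\qquad U(r_\pm)=0,\qquad U'(r_\pm)=\mp r_\pm .
$$

It remains to list the Bach-flat metrics among these, as in \cite{hs,tf}. We have $s=-6U_3-12U_4r$, $|\nabla r|^2=U/r$ and $\Delta r=U'/r$. From these, $\kappa$ is constant if and only if $U_4(U_1U_3-4U_0U_4)=0$, and $U_4\neq0$ as $s$ is not constant.

Scale so that $r_-r_+=1$, and put $S=r_-+r_+>2$ and $Q=(r-r_-)(r_+-r)$. The boundary conditions give $\sqrt{S^2-4}\,U=rQ+\nu Q^2$ for some $\nu$. The equation $U_1U_3=4U_0U_4$ becomes $(1+2\nu S)^2=4\nu^2$. So for a sign $\varepsilon=\pm1$,
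\begin{equation}\label{calabi2}
U=\frac{Q}{\sqrt{S^2-4}}\left(r-\frac{Q}{2(S-\varepsilon)}\right),\qquad\frac{\chi(\Sigma)}k=\frac{S^2-2\varepsilon S-2}{(S-\varepsilon)\sqrt{S^2-4}} .
\end{equation}
The derivative of the last expression has the sign of $\varepsilon(S^3+6S)-16$. As $S$ goes from $2$ to $\infty$, the expression increases from $-\infty$ to $1$ if $\varepsilon=1$, and decreases from $\infty$ to $1$ if $\varepsilon=-1$. So there is exactly one pair $(S,\varepsilon)$ when $k\neq\chi(\Sigma)$, and none when $k=\chi(\Sigma)$.

Since $Q\leq(S-2)r$, the polynomial $U$ is positive on $(r_-,r_+)$, and so it defines a metric. Its scalar curvature is a positive multiple of $r-\varepsilon$. It changes sign unless $\varepsilon=-1$, which means $\Sigma=\CP^1$ and $k=1$ and gives the Page metric. This finishes the proof of Theorem (\ref{thm_main}).

\subsection{Proof of Theorem (\ref{thm_main2})}
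\emph{Uniqueness.} In Section (\ref{sec_f}) we associated to $h$ a solution $u$ on a Delzant polygon. By Lemma (\ref{lemma_polygon}) the profile $f$ is integral and determines the polygon. We set $v=u|_F$.

Let $u$ and $\tilde u$ be two solutions with the same $(\beta,f,v)$. The function $\varphi=u-\tilde u$ is smooth and vanishes on $F$. Both solutions have scalar curvature $\beta y$ and $\Theta=1$ on $F$, so Equation (\ref{ibp}) gives
$$
\int_P(u^{ij}-\tilde u^{ij})(u_{ij}-\tilde u_{ij})=0 .
$$
The integrand is negative wherever the two Hessians differ. So they agree, and the metrics are equivariantly isometric.

\emph{Existence.} Let $(\beta,f,v)$ be as in (2). Integrality at a highest break point gives $\beta f^3>-12$. So Lemma (\ref{lemma_polygon}) defines a smooth family of labelled polygons $P_t=P(f,t\beta)$ for $t\in[0,1]$. By Lemma (\ref{lemma_start}) there is a solution on $P_0$. Choose a smooth path $v_t$ of potentials from its boundary value to $v$.

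Let $I$ be the set of $t$ for which $P_t$ carries a solution with boundary value $v_t$. It contains $0$, and it is closed by Proposition (\ref{prop_est}). To see that it is open, consider the equations
\begin{equation}\label{bvp}
\scal(u)=(t\beta+\lambda)y,\qquad u|_F=v_t,\qquad\Theta|_F=1,
\end{equation}
for $u$ and $\lambda\in\bbR$. As in \cite{do2}, identify nearby polygons by diffeomorphisms which preserve $l_i$ near $E_i$, and here also $y$ near $F$. Use the H\"older spaces $C^{4,\alpha}$ defined by the charts. The problem then depends smoothly on $t$ and on the smooth part of $u$. The linearisations of $\scal$ and $\Theta$ in the direction $\varphi$ are
$$
(\Gamma^{ij})_{ij}\quad\text{and}\quad-\Gamma^{11},\qquad\text{where }\Gamma^{ij}=u^{ia}\varphi_{ab}u^{bj}.
$$

The first is the Lichnerowicz operator, which in charts has principal part $\Delta^2$. To leading order, the boundary operators are $\varphi$ and its second normal derivative, so the boundary value problem is elliptic. Differentiating Equation (\ref{ibp}) in $u$ shows that
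$$
\int_P(\Gamma^{ij})_{ij}\,\tilde\varphi=\int_Pu^{ia}\varphi_{ab}u^{bj}\tilde\varphi_{ij}
$$
whenever $\tilde\varphi$ and $\Gamma^{11}$ vanish on $F$. So the problem is self-adjoint, and its kernel consists of the affine functions vanishing on $F$, that is, the multiples of $y$. The parameter $\lambda$ accounts for the cokernel.

By the implicit function theorem and elliptic regularity, Equation (\ref{bvp}) has a smooth solution for $t$ near any point of $I$. Equation (\ref{ibp}) with $\varphi=y$, together with Equation (\ref{balance}), gives $\lambda=0$. By Lemma (\ref{lemma_kappa}), $u$ is a solution. Hence $I=[0,1]$.

The polygon $P_1$ is Delzant. So its solution defines a smooth K\"ahler metric $g$ on a compact, simply connected, toric surface with boundary, and $y$ is a boundary defining function. The metric $h=g/y^2$ is the one we wanted.

\emph{Optimality.} Let $\beta=1$ and $y_0^3>24$. For $p,q>0$ with $p+q=H(y_0)$, the profile with slopes $p,-q$ and maximum $y_0$ is integral. In lattice coordinates its polygon is the triangle $x_1,x_2\geq0$, $y=y_0-px_1-qx_2\geq0$.

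Suppose there is a solution. Apply Equation (\ref{ibp}) to $\varphi=\max(0,1-x_1/a-x_2/b)$, where $a<y_0/p$ and $b<y_0/q$. We get
$$
0\leq\frac{a+b}2-\frac{ab}6\left(y_0-\frac{pa+qb}4\right).
$$
Take $a=p^{-1/2}$, let $b\to y_0/q$ and divide by $a$. As $p\to0$ the right hand side tends to $\frac12-y_0^2/(8H(y_0))$, which is negative exactly when $y_0^3>24$. So there is no solution for small $p$. This finishes the proof of Theorem (\ref{thm_main2}).

\subsection{Proof of Corollary (\ref{cor_main})}
If $\beta=-1$ then $H'<0$, so all self-intersections are at most $-3$ by Lemma (\ref{lemma_polygon}). For existence we construct integral profiles with $\beta f^3<24$.

Suppose $k_1,\cdots,k_{d-1}\geq3$ are given. Choose $m_0>0>m_1$ and define the other slopes by $m_{i-1}+m_{i+1}=k_im_i$. The differences $m_{i-1}-m_i$ are positive and strictly increasing. Define $y_i>0$ by $H(y_i)=m_{i-1}-m_i$, on the interval where $H$ decreases. This is always possible if $\beta=-1$, and it is possible for $\beta=1$ once $m_0-m_1>H(6^{1/3})$. The $y_i$ decrease, so there is a profile with slopes $m_i$ and values $y_i$ at its break points. It satisfies
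$$
\int_{z_i}^{z_{i+1}}H'(f)=\frac{H(y_{i+1})-H(y_i)}{m_i}=2-k_i,
$$
so it is integral and gives self-intersections $-k_i$.

For the last family take $\beta=1$ and $6<y_0^3<24$. Let $f$ equal $y_0$ on an interval of length $(e+2)/H'(y_0)$. On its left use the slopes $\mu_1,\cdots,\mu_{j+1}$, where $\mu_0=0$, $\mu_1=H(y_0)$ and $\mu_{i-1}+\mu_{i+1}=a_i\mu_i$. For $i\geq1$ the differences $\mu_{i+1}-\mu_i$ are at least $H(y_0)$ and strictly increasing. So they equal $H(y_i)$ for a decreasing sequence $y_i<6^{1/3}$, which we take as the values of $f$ at its break points. Do the same on the right with the $b_i$. The computation above shows that $f$ is integral and has the required self-intersections.

In each case Theorem (\ref{thm_main2}) gives a metric for every $v$. Since $h$ determines $g$, $s$ and the metric transverse to $K$ at infinity, these metrics form an infinite-dimensional family up to isometry.

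\end{document}
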